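# The automorphism group of the free associative algebra of rank three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field of characteristic zero. We determine generators of the automorphism group of $K\langle x,y,z\rangle$ and classify the locally nilpotent derivations of this algebra. It follows that every automorphism of $K\langle x,y,z\rangle$ is stably tame, and that an automorphism of $K[x,y,z]$ lifts to the free algebra if and only if it is tame. In particular, the Nagata automorphism does not lift. We also prove linearization of $\mathbb G_m$-actions and the cancellation conjecture in rank three.

## 1. Introduction

Throughout, $K$ is a field of characteristic zero and $R=K\langle z,x,y\rangle$. An automorphism is *elementary* if it replaces one variable $v$ by $cv+h$, where $c\in K^*$ and $h$ does not involve $v$. It is *tame* if it is a product of elementary automorphisms.

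### Previous results

In rank two all automorphisms are tame, by Makar-Limanov [ML1] and Czerniakiewicz [Cz]. Drensky and Makar-Limanov [DM] combined this with Rentschler's theorem [Re] to describe the locally nilpotent derivations in rank two and their kernels.

In rank three, Umirbaev [U] proved that the Anick automorphism
$$x\mapsto x+z(xz-zy),\qquad y\mapsto y+(xz-zy)z,\qquad z\mapsto z$$
is wild. Drensky and Yu [DY1] found further wild automorphisms and wild coordinates.

The strongest structural results known to me concern automorphisms that *fix $z$*. Belov-Kanel and Yu [BY1, BY2] found generators for this subgroup and proved that its elements are stably tame. They also showed that none of its elements lifts the Nagata automorphism of $K[x,y,z]$. Without the assumption that $z$ is fixed, the lifting problem and the stable tameness problem remained open; see [UY, BY1, BBRY].

Effective actions of an $n$-dimensional torus on the free algebra of rank $n$ are linearizable [EKRYZ]. The cancellation conjecture for free associative algebras was posed, and proved in rank two, by Drensky and Yu [DY2].

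### New results

The ring $S=K[z_0,z_1]$ acts on any algebra containing $z$ by $z_0^iz_1^j\cdot u=z^iuz^j$. A pair $a,b\in S$ is *coprime* if it has no common nonunit factor, and *unimodular* if $aS+bS=S$. Consider two families of automorphisms fixing $z$.

* **(L)** $\binom xy\mapsto B\cdot\binom xy$, where $B\in GL_2(S)$.
* **(A)** $x\mapsto x+a\cdot h,\ \ y\mapsto y+b\cdot h$, where $a,b$ are coprime, $w=b\cdot x-a\cdot y$, and $h\in K\langle z,w\rangle$.

A map of type (A) fixes $w$, so replacing $h$ by $-h$ gives its inverse. The Anick automorphism has $a=z_0$, $b=z_1$, $h=w$. These two families are the generators found in [BY1, BY2] for the stabilizer of $z$.

**Theorem 1.1.** *The group $\operatorname{Aut}R$ is generated by the tame automorphisms and the automorphisms of types* (L) *and* (A).

**Theorem 1.2.** *A derivation of $R$ is locally nilpotent if and only if it is conjugate to one of the form*
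$$\delta z=0,\qquad \delta x=f(z)+a\cdot h,\qquad \delta y=g(z)+b\cdot h,$$
*where $f,g\in K[z]$, the pair $a,b\in S$ is coprime, and $h\in K\langle z,\,b\cdot x-a\cdot y\rangle$. In particular, every locally nilpotent derivation of $R$ kills a member of a free generating set.*

The last assertion is false for $K[x,y,z]$, by Freudenburg [Fr].

**Theorem 1.3.** *If $R$ is the direct sum of the eigenspaces of a derivation $D$, then $R$ has a free generating set of eigenvectors of $D$. Hence every $\mathbb G_m$-action on $R$ is linearizable. If $K$ is algebraically closed, so is every torus action.*

**Corollary 1.4.**

1. *An automorphism of $K[x,y,z]$ lifts to an automorphism of $R$ if and only if it is tame. In particular, the Nagata automorphism does not lift.*
2. *Every automorphism of $R$ becomes tame after adjoining one fixed variable.*
3. *If the free product $A*K[t]$ is isomorphic to $R$, then $A\cong K\langle x,y\rangle$.*

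### Method

We simplify the Newton polytope of a locally finite derivation, in the spirit of the two-variable arguments of Rentschler and Makar-Limanov. Two facts make this work in rank three.

* A locally nilpotent derivation of a free algebra that preserves the augmentation ideal kills an element with nonzero linear part (Section 3).
* The obstruction to tame simplification gives a degeneration of $R$ to a singular algebra, on which the leading part of the derivation must kill $z$ (Section 4).

Theorem 1.1 follows by applying the resulting normal form to the Euler derivation.

Beyond standard algebra and convexity, the three theorems use only the following results.

* **Cohn's theorem** [Co]. Over a free associative algebra over a field, submodules of free modules are free, and the rank of a free module is well defined.
* **Makar-Limanov's Freiheitssatz** [ML2]. In characteristic zero, if $f\in K\langle x_1,\dots,x_n\rangle$ involves $x_n$, then the two-sided ideal $(f)$ meets $K\langle x_1,\dots,x_{n-1}\rangle$ in zero.

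## 2. Preliminaries

A *basis* of $R$ is an ordered free generating set, and its members are *variables*. The current basis is always written $(z,x,y)$. A *move* is a change of the current basis that is tame or of type (L) or (A). Permutations of the variables are tame. A *class* is an equivalence class of bases under sequences of moves. Theorem 1.1 says that there is only one class.

A *weight* $\omega$ assigns a real number to each variable and so defines a grading. It is *positive* if all these numbers are positive. A derivation $\delta\ne0$ is a finite sum of homogeneous derivations. Write $\deg_\omega\delta$ for the largest degree that occurs, and $\delta_\omega$ for the corresponding *top component*. Put $\deg_\omega 0=-\infty$.

A derivation is *locally finite* if every element lies in a finite-dimensional invariant subspace. If $\bar u$ is the top component of $u$ and $\delta_\omega^k\bar u\neq0$, then $\delta_\omega^k\bar u$ is the top component of $\delta^ku$. This gives three standard facts.

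* $\delta_\omega$ kills the top component of every element killed by $\delta$.
* If $\delta$ is a locally nilpotent derivation (LND), then so is $\delta_\omega$.
* If $\delta$ is locally finite and $\deg_\omega\delta>0$, then $\delta_\omega$ is an LND.

For a set $\Omega$ of weights, *$\Omega$-homogeneous* means homogeneous for each $\omega\in\Omega$. An *$\Omega$-move* is an elementary move that replaces a variable by an $\Omega$-homogeneous element of the same weights. It leaves all the gradings in $\Omega$ unchanged.

For an LND $\delta$ and $u\neq0$, let $\nu(u)$ be the largest $k$ with $\delta^ku\ne0$. This is the $t$-degree of $\exp(t\delta)u$. We call $\delta^{\nu(u)}u$ the *last derivative* of $u$.

In the next two lemmas, $F=K\langle U\sqcup V\rangle$ has finite rank and $C=K\langle U\rangle$.

**Lemma 2.1.** *If $\xi\in F\setminus C$, then the homomorphism $K\langle U,v\rangle\to F$ that fixes $U$ and sends $v$ to $\xi$ is injective.*

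*Proof.* Order words by $V$-degree, then by length, then lexicographically. The leading word $\xi_0$ of $\xi$ contains a letter of $V$. For a word $W$ in $U$ and $v$, the leading word of $W(\xi)$ is $W(\xi_0)$. One recovers $W$ from $W(\xi_0)$ by locating the letters of $V$. So the images of distinct words have distinct leading words. ∎

**Lemma 2.2.** *Let $\delta$ be a derivation of $F$ and let $v\in V$.*

(a) *Suppose that $\delta$ is an LND, $\delta C=0$, and the last derivative of $v$ is not in $C$. Then $\nu(h)=\nu(v)\deg_vh$ for every nonzero $h\in K\langle U,v\rangle$.*

(b) *If $V=\{v\}$, $\delta$ is an LND and $\delta C=0$, then $\delta v\in C$.*

(c) *Suppose that $V=\{v\}$, $\delta$ is locally finite, $\delta C\subseteq C$, and $\deg_\omega(\delta|_C)\le0$ for a positive weight $\omega$ on $U$. Then $\delta v\in Kv+C$. Hence $\deg_\omega\delta\le0$ for a positive extension of $\omega$.*

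*Proof.* (a) Put $k=\nu(v)$ and $m=\deg_vh$. The coefficient of $t^{km}$ in $\exp(t\delta)h$ is obtained by substituting $\delta^kv/k!$ for $v$ in the part of $h$ of $v$-degree $m$. It is nonzero by Lemma 2.1, and no higher power of $t$ occurs.

(b) Otherwise, replace $\delta$ by its top component for the $v$-degree, which has degree $\ge0$. Then every nonzero $\delta^kv$ involves $v$. Part (a) gives $\nu(v)-1=\nu(\delta v)\ge\nu(v)$, which is absurd.

(c) Give $v$ a very large weight. If $\delta v\notin Kv+C$, then $\delta_\omega$ has positive degree, kills $C$, and sends $v$ outside $C$. It is an LND, contrary to (b). ∎

Let $R_+$ be the ideal generated by $x,y$. It is a free $S$-module, with basis the words that begin and end with a letter other than $z$. Therefore, for coprime $a,b$ and $u,v\in R_+$,
$$b\cdot u=a\cdot v\quad\Longrightarrow\quad (u,v)=(a\cdot h,\ b\cdot h)\ \text{ for a unique }h\in R_+.\tag{2.1}$$
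The same holds in any free algebra in which $z$ is a variable.

## 3. Constants with nonzero linear part

**Lemma 3.1.** *Let $\delta$ be an LND of a free algebra $F$ over a field of characteristic zero. Let $M\ne0$ be a free right $F$-module of finite rank. Let $\nabla\colon M\to M$ be a locally nilpotent additive map with*
$$\nabla(mu)=\nabla(m)u+m\,\delta u .$$
*Then $\nabla$ kills a member of some $F$-basis of $M$.*

*Proof.* We use induction on the rank. For $\phi\in\operatorname{Hom}_F(M,F)$ put $\nabla\phi=\delta\circ\phi-\phi\circ\nabla$. This map is again $F$-linear, and
$$(\nabla^k\phi)(m)=\sum_j(-1)^j\binom kj\,\delta^{k-j}\big(\phi(\nabla^jm)\big).$$
Since $M$ is finitely generated, $\nabla$ is locally nilpotent on $\operatorname{Hom}_F(M,F)$.

Choose a basis element $m$ and a functional $\phi$ with $\phi(m)=1$. If $\nabla m=0$ we are done. Otherwise take $k\ge1$ and $l\ge0$ maximal with $\nabla^km\ne0$ and $\psi:=\nabla^l\phi\ne0$. The Leibniz rule gives
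$$0=\delta^{k+l}\big(\phi(m)\big)=\binom{k+l}{k}\,\psi(\nabla^km).$$
Thus $\ker\psi\neq0$. Also $\ker\psi$ is $\nabla$-stable, because $\nabla\psi=0$.

By Cohn's theorem, the nonzero right ideal $\psi(M)$ is free. So $\ker\psi$ is a direct summand of $M$ with a free complement, and it is free of smaller rank. Apply the induction hypothesis to $\ker\psi$. ∎

The ideal $\mathfrak m$ generated by the variables is a free right module on the variables. No member of a module basis of $\mathfrak m$ lies in $\mathfrak m^2$. This gives the following.

**Corollary 3.2.** *An LND of $R$ that preserves $\mathfrak m$ kills an element of $\mathfrak m\setminus\mathfrak m^2$.*

We also need a version relative to $z$.

**Lemma 3.3.** *Let $\delta$ be an LND of $R$ with $\delta z=0$. Suppose that $\delta$ is homogeneous of degree $\ge0$ for the weight $(0,1,r)$.*

(a) *If $r=1$, then $\delta$ kills a nonzero element of $S\cdot x+S\cdot y$.*

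(b) *If $r>1$ and $\delta x\ne0$, then $\delta(y+h)=0$ for some $h\in K\langle z,x\rangle$ that is homogeneous of weight $r$ or is zero.*

*Proof.* Let an indeterminate $\lambda$ act on $R_+$ as left multiplication by $z$. Then $M=K(\lambda)\otimes_{K[\lambda]}R_+$ is a free right module on $x,y$ over $K(\lambda)\langle z,x,y\rangle$, and it contains $R_+$. The derivation $\delta$ acts $K(\lambda)$-linearly and locally nilpotently on this algebra and on $M$.

By Lemma 3.1, $\delta$ kills a basis element $u=xc_1+yc_2$. Hence it kills all homogeneous components of $u$. Since $u$ is a basis element, the weight-zero components $c_1^0,c_2^0$ generate the unit ideal of $K(\lambda)[z]$.

(a) Clear denominators in the component $xc_1^0+yc_2^0$.

(b) The weight-one component of $u$ is $xc_1^0$. Since $\delta x\neq0$ and $R_+$ is torsion-free over $S$, we get $c_1^0=0$. Hence $c_2^0\in K(\lambda)^*$. Clearing denominators in the weight-$r$ component gives
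$$\delta\big(p_1(z)y+h_1\big)=0,$$
where $p_1\ne0$ and $h_1\in K\langle z,x\rangle$ has weight $r$. By left-right symmetry we also have $\delta\big(yp_2(z)+h_2\big)=0$, with $p_2,h_2$ of the same kind.

So $\delta$ kills $h_1p_2(z)-p_1(z)h_2\in K\langle z,x\rangle$, which has weight $r$. We have $\nu(x)>0$, and the last derivative of $x$ lies in $R_+$. Lemma 2.2(a) therefore gives $h_1p_2(z)=p_1(z)h_2$.

The polynomials $p_1(z_0)$ and $p_2(z_1)$ are coprime. By (2.1), $h_1=p_1(z)h$ with $h\in K\langle z,x\rangle$. Then $\delta(y+h)=0$. ∎

**Lemma 3.4.** *An LND $\delta\neq0$ of $R$ that is homogeneous for the multidegree kills two of the three variables.*

*Proof.* Let $s\in\mathbb Z^3$ be its multidegree. If some coordinate of $s$ is $-1$, then $\delta$ kills the other two variables.

Otherwise $s\ge0$, so $\delta$ preserves $\mathfrak m$. By Corollary 3.2 and homogeneity, $\delta$ kills a variable, say $z$. By Lemma 3.3(a) and homogeneity, it kills $c\cdot x$ or $c\cdot y$ for some nonzero $c\in S$. So it kills $x$ or $y$. ∎

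## 4. Filtrations attached to a coprime pair

Fix a basis and a coprime pair $a,b$, and put $w=b\cdot x-a\cdot y$. For real $r\ge1$, assign the weights $0,1,r,r$ to $z,w,x,y$. Let $R^r_s$ be the span of all products of these four elements of total weight at most $s$.

For $r=1$ this is the filtration by the weight $(0,1,1)$. For $(a,b)=(0,1)$ it is the filtration by the weight $(0,1,r)$.

To compute the associated graded algebra, define
$$\iota\colon R\to K\langle z,x,y,q\rangle,\qquad z\mapsto z,\quad x\mapsto x+a\cdot q,\quad y\mapsto y+b\cdot q .$$
Then $\iota(w)=w$. In the target, give $z,x,y,q$ the bidegrees $(0,0),(1,0),(1,0),(0,1)$, and give bidegree $(i,j)$ the weight $i+rj$.

By Lemma 2.1, $H=K\langle z,w,q\rangle$ is free on $z,w,q$. Let $G\subseteq H$ be the subalgebra generated by $z$, $w$, $X=a\cdot q$ and $Y=b\cdot q$.

**Lemma 4.1.** *The algebra $G$ has the presentation $\langle z,w,X,Y\mid b\cdot X=a\cdot Y\rangle$. An element $u$ lies in $R^r_s$ if and only if $\iota(u)$ has weight at most $s$. For $r>1$, the map $\iota$ induces an isomorphism $\operatorname{gr}R\cong G$.*

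*Proof.* By coprimality, $S^2/S(b,-a)$ is isomorphic to the ideal $I=aS+bS$. So the presented algebra is the tensor algebra over $K[z]$ of the bimodule $Sw\oplus Iq$, while $H$ is the tensor algebra of $Sw\oplus Sq$.

Both bimodules are torsion-free, hence flat, over $K[z]$ on each side. Their inclusion therefore induces injections on all tensor powers. This proves the presentation.

For $r>1$, the classes of $z,w,x,y$ in degrees $0,1,r,r$ generate $\operatorname{gr}R$ and satisfy the relation. This gives a surjection $G\to\operatorname{gr}R$. Its composite with $\operatorname{gr}\iota$ is the identity of $G$, so both maps are isomorphisms. Injectivity of $\operatorname{gr}\iota$ gives the description of $R^r_s$.

For $r=1$ that description holds because $\iota$ is homogeneous and injective. ∎

For a derivation $\delta\neq0$ of $R$, let $e(r)$ be the least number such that $\delta R^r_s\subseteq R^r_{s+e(r)}$ for all $s$. It suffices to test this on $z,w,x,y$. Hence
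$$e(r)=\max_{(i,j)\in\Sigma}(i+rj)\tag{4.1}$$
for a finite set $\Sigma$ independent of $r$. Explicitly, $\Sigma$ consists of the bidegrees occurring in $\iota(\delta z),\iota(\delta w),\iota(\delta x),\iota(\delta y)$, minus $(0,0),(1,0),(0,1),(0,1)$ respectively.

Always $j\ge-1$. So $e(r)+r$ is continuous, piecewise linear and nondecreasing.

For $r>1$, the derivation $\delta$ induces a derivation $\delta_r$ of $G$, homogeneous of degree $e(r)$. The bidegrees of its nonzero components are exactly the maximizers in (4.1). If $\delta$ is locally finite and $e(r)>0$, then $\delta_r$ is an LND, as in Section 2.

**Lemma 4.2.** *Suppose that $a,b$ is not unimodular. Let $\varepsilon$ be an LND of $G$, homogeneous of positive degree for the weights $0,1,r,r$ of $z,w,X,Y$. Then $\varepsilon z=0$.*

*Proof.* We may assume that $K$ is algebraically closed. Then $a$ and $b$ have a common zero. Put $\zeta=\varepsilon z$, which lies in the ideal generated by $w,X,Y$. Write $\partial_i=\partial/\partial z_i$. We first prove that
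$$\zeta\in G(z-\lambda)G\quad\text{for some }\lambda\in K.\tag{4.2}$$

*Case 1: there is a common zero $(\lambda,\lambda)$.* Let $k\ge1$ be the smaller of the orders of vanishing of $a(t,t)$ and $b(t,t)$ at $\lambda$. It is finite, because $z_0-z_1$ does not divide both $a$ and $b$.

Put $T=K[t]/(t-\lambda)^k$. By Lemma 4.1 there is a homomorphism $\pi$ from $G$ to the free $T$-algebra $T\langle w,X,Y\rangle$ that sends $z$ to $t$ and fixes the other letters. Applying $\pi\varepsilon$ to the defining relation gives
$$\pi(\zeta)\ell_0+\ell_1\pi(\zeta)=0,\qquad \ell_i=(\partial_ib)(t,t)\,X-(\partial_ia)(t,t)\,Y.\tag{4.3}$$
By the chain rule, $\ell_0+\ell_1$ is $(t-\lambda)^{k-1}$ times a nonzero linear form over $K$.

Let $\zeta_0$ be the image of $\zeta$ in $G/(z-\lambda)=K\langle w,X,Y\rangle$. Abelianizing (4.3) shows that $\zeta_0$ has zero abelianization.

Now take the lowest power of $t-\lambda$ that occurs in $\ell_0$ or $\ell_1$. Its coefficient in (4.3) gives
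$$\zeta_0m_0+m_1\zeta_0=0,$$
where $m_0,m_1$ are linear forms, not both zero.

Suppose $\zeta_0\ne0$. Then both forms are nonzero. Each homogeneous component of $\zeta_0$ of positive degree must have the form $m_1\zeta'$, where $\zeta'$ satisfies the same equation. By induction $\zeta_0\in K[m_1]$, so its abelianization is nonzero. This contradiction shows that $\zeta_0=0$, which is (4.2).

*Case 2: no common zero lies on the diagonal.* Choose a common zero $(\lambda,\lambda')$, with maximal ideal $\mathfrak n\subset S$. Let $k\geq1$ be maximal with $a,b\in\mathfrak n^k$, and put $T=S/\mathfrak n^k$.

Some first partial derivative of $a$ or $b$ is nonzero in $T$. By left-right symmetry we may assume that
$$c=\xi\,\partial_0b-\eta\,\partial_0a$$
is a nonzero element of $\mathfrak n^{k-1}/\mathfrak n^k$ for some $\xi,\eta\in K$.

Define a homomorphism $\pi$ from $G$ to the upper triangular matrices over $T\langle w,q\rangle$ by
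$$z\mapsto\begin{pmatrix}z_0&0\\0&z_1\end{pmatrix},\quad w\mapsto\begin{pmatrix}w&0\\0&0\end{pmatrix},\quad X\mapsto\begin{pmatrix}a(z_0,z_0)q&\xi\\0&0\end{pmatrix},\quad Y\mapsto\begin{pmatrix}b(z_0,z_0)q&\eta\\0&0\end{pmatrix}.$$
The relation is respected because $a=b=0$ in $T$.

The element $z_0-z_1$ is a unit of $T$. So there is a strictly upper triangular matrix $B$ such that the $\pi$-derivation $\Delta(u)=\pi(\varepsilon u)-[\pi(u),B]$ satisfies
$$\Delta z=\operatorname{diag}\big(\pi(\zeta)_{11},\,0\big).$$
Apply $\Delta$ to the defining relation and take the $(1,2)$ entry. The terms containing $\Delta X$ and $\Delta Y$ have coefficients $b$ and $a$, so they vanish. What remains is $c\,\pi(\zeta)_{11}=0$.

Hence $\pi(\zeta)_{11}\equiv0\pmod{\mathfrak n}$. This says that $\zeta$ maps to zero in $H/(z-\lambda)=K\langle w,q\rangle$. Since $a(\lambda,\lambda)$ and $b(\lambda,\lambda)$ are not both zero, the presentation of $G$ shows that $G/(z-\lambda)\to H/(z-\lambda)$ is an isomorphism. This proves (4.2).

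*Conclusion.* By (4.2), the ideal $(z-\lambda)$ of $G$ is $\varepsilon$-stable. So the automorphism $\exp\varepsilon$ maps it onto itself. Put $Z=(\exp\varepsilon)z$. Then $z-\lambda$ lies in the ideal of $H$ generated by $Z-\lambda$.

By the Freiheitssatz, $Z$ involves neither $w$ nor $q$. But $\varepsilon z$ is a homogeneous component of $Z$ of positive weight. Therefore $\varepsilon z=0$. ∎

The next lemma is the reduction step.

**Lemma 4.3.** *Let $\delta$ be a locally finite derivation of $R$ with $n=\deg_{(0,1,1)}\delta>0$. Suppose that $\bar\delta=\delta_{(0,1,1)}$ kills $c\cdot w$ for some nonzero $c\in S$. Suppose also that $\delta z=0$ or that $a,b$ is not unimodular. Then:*

(a) *$\bar\delta x$ and $\bar\delta y$ lie in $K\langle z,w\rangle$.*

(b) *Either $e(n+1)=0$, or a move of type* (A) *gives a basis in which $\deg_{(0,1,1)}\delta<n$.*

*If $(a,b)=(0,1)$ and $\delta$ is $\Omega$-homogeneous, the move in* (b) *can be taken to be an $\Omega$-move on $y$.*

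*Proof.* Suppose that $r>1$ and $e(r)>0$. Then $\delta_rz=0$, by hypothesis or by Lemma 4.2. Hence $b\cdot\delta_rX=a\cdot\delta_rY$. By (2.1) in $H$, the derivation $\delta_r$ extends to $H$, with
$$a\cdot\delta_rq=\delta_rX,\qquad b\cdot\delta_rq=\delta_rY .$$
The same equalities hold for all powers of $\delta_r$. So the extension is a homogeneous LND.

(a) At $r=1$, the element $\iota(\delta(c\cdot w))$ has weight less than $1+e(r)$, and $e(r)>0$. By continuity both inequalities persist for $r$ slightly larger than $1$.

For these $r$ we get $\delta_r(c\cdot w)=0$, so $\delta_rw=0$. By Lemma 2.2(b), $\delta_rq\in K\langle z,w\rangle$. All maximizers in (4.1) therefore have $j=-1$, and
$$e(r)=n+1-r\tag{4.4}$$
for $r$ close to $1$.

It follows that every $(i,j)\in\Sigma$ with $i+j=n$ has $j=-1$. So $\iota(\bar\delta x)$ and $\iota(\bar\delta y)$ have bidegree $(n+1,0)$. Hence $\bar\delta x,\bar\delta y\in R^r_{n+1}$ for every $r$. Taking $r>n+1$ proves (a).

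(b) If (4.4) holds on all of $[1,n+1]$, then $e(n+1)=0$. Otherwise let $[1,\rho]$ be the largest interval on which it holds. Then $1<\rho<n+1$ and $e(\rho)>0$, and some maximizer at $\rho$ has $j\ge0$. By Lemma 2.2(b), $\delta_\rho w\ne0$.

Lemma 3.3(b), applied to $H$, gives $h\in K\langle z,w\rangle$ of weight $\rho$ with $\delta_\rho(q+h)=0$. Make the move
$$x'=x+a\cdot h,\qquad y'=y+b\cdot h .$$
It changes neither $w$ nor the filtration $R^\rho$, and $\delta_\rho$ kills the classes of $x'$ and $y'$.

Let $e'$ be the function (4.1) for the new basis. Its maximizers at $\rho$ come from $\delta z$ or $\delta w$, so they have $j\ge0$. Thus $e'(r)+r$ is strictly increasing just to the left of $\rho$, and
$$e'(1)+1<e'(\rho)+\rho=e(\rho)+\rho=n+1 .$$
This proves (b).

Finally, let $(a,b)=(0,1)$. Then $\delta_\rho$ is the top component $\delta_{(0,1,\rho)}$, with $q$ written for $y$. If $\delta$ is $\Omega$-homogeneous, we may replace $y+h$ by its $\Omega$-homogeneous component containing $y$. ∎

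## 5. Reduction of the Newton polytope

Fix a basis. The *support* of a derivation $\delta\neq0$ is the set of multidegrees $s=(s_z,s_x,s_y)$ of its nonzero multihomogeneous components. It is a finite subset of $\mathbb Z^3_{\ge-1}$. Its convex hull is the *Newton polytope* $P(\delta)$.

We have $\deg_\omega\delta=\max_{u\in P(\delta)}\omega\cdot u$, and $P(\delta_\omega)$ is the face on which this maximum is attained.

**Lemma 5.1.** *Let $\delta\ne0$ be locally finite and $\Omega$-homogeneous, with $\delta z=0$. Suppose that some weight in $\Omega$ is nonzero on $z$. After $\Omega$-moves on $x$ and $y$, one of the following holds.*

(a) *$\deg_{(0,\alpha,\beta)}\delta\le0$ for some $\alpha,\beta>0$.*

(b) *The integer $n=\deg_{(0,1,1)}\delta$ is positive, and the support contains points $(k,\,n+1,\,-1)$ and $(k',\,-1,\,n+1)$ with $k,k'>n$.*

*Proof.* Use such moves to minimize the integer $n=\deg_{(0,1,1)}\delta\ge-1$. If $n\le0$, then (a) holds. So assume $n>0$.

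By Lemma 3.3(a), the LND $\bar\delta=\delta_{(0,1,1)}$ kills a nonzero element $w=b\cdot x-a\cdot y$. We may take $w$ to be $\Omega$-homogeneous. Then $a$ and $b$ are homogeneous polynomials, since $z$ has a nonzero weight. Dividing by their greatest common divisor, we may assume that they are coprime.

Suppose that one of them is a nonzero scalar, say $b$. Replacing $x$ by $w$ is an $\Omega$-move that preserves the $(0,1,1)$-grading. So we may assume $(a,b)=(0,1)$. Lemma 4.3(b) and the minimality of $n$ give $\deg_{(0,1,n+1)}\delta=0$, which is (a).

Otherwise $a$ and $b$ are nonzero forms of positive degree. By Lemma 4.3(a), $\bar\delta x$ and $\bar\delta y$ are polynomials in $z,w$, homogeneous of degree $n+1$ in $w$. So all their monomials in $z,x,y$ have $z$-degree greater than $n$.

Both elements are nonzero, because $\bar\delta\neq0$ and $b\cdot\bar\delta x=a\cdot\bar\delta y$. By Lemma 2.1, $\bar\delta y$ remains nonzero when we set $y=0$, and $\bar\delta x$ remains nonzero when we set $x=0$. This gives (b). ∎

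**Proposition 5.2.** *Let $\delta$ be a locally finite derivation of $R$. Every class contains a basis in which one of the following holds.*

(I) *$\deg_\omega\delta\le0$ for a positive weight $\omega$.*

(II) *$\delta$ preserves all terms of the filtration $R^r$ for some coprime pair $a,b$ and some integer $r\ge1$. Moreover, either $r=1$ or the pair is not unimodular.*

*Proof.* We may assume $\delta\ne0$.

**Step 0: choice of a minimal basis.** For $u\in\mathbb R^3$ put
$$\Lambda(u)=\Big(\min_iu_i,\ \ \min_{i<j}(u_i+u_j),\ \ u_1+u_2+u_3\Big),$$
and order these triples lexicographically. The three components are continuous, concave and nondecreasing. They determine $u$ up to permutation.

We claim that
$$u\ne p,\quad \Lambda(u)\ge\Lambda(p)\quad\Longrightarrow\quad\Lambda\big((1-t)p+tu\big)>\Lambda(p)\quad(0<t<1).\tag{5.1}$$
Concavity gives the weak inequality. Equality would give three distinct collinear points with the same value of $\Lambda$. They would have the same Euclidean norm, which is impossible.

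For a polytope $P$ let $\Lambda(P)=\max_P\Lambda$. By Carathéodory's theorem,
$$\Lambda(P(\delta))=\Lambda\big(\operatorname{conv}(s_1,\dots,s_4)\big)$$
for some four points $s_i$ of the support. The right side is a nondecreasing function of $(s_1,\dots,s_4)\in\mathbb Z^{12}_{\ge-1}$. By Dickson's lemma, its values contain no infinite strictly decreasing sequence.

We can therefore choose a basis in the given class that minimizes $\Lambda(P(\delta))$. Write $P=P(\delta)$. Let $p\in P$ maximize $\Lambda$, and put $\mu=\min_ip_i$.

**Step 1: the case $\mu\le0$.** Here $P$ misses the open positive orthant. By separation, $\deg_\omega\delta\le0$ for some nonzero $\omega\ge0$. Up to permutation and scaling there are four cases.

* If $\omega$ is positive, then (I) holds.
* If $\omega=(0,1,1)$, then (II) holds with $r=1$.
* If $\omega=(0,1,r)$ with $r>1$, then $\delta$ preserves $K[z]$ and $K\langle z,x\rangle$. Three applications of Lemma 2.2(c) give (I).
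* If $\omega=(1,0,0)$, then $\delta$ preserves $C=K\langle x,y\rangle$. Let $\delta'$ agree with $\delta$ on $C$ and kill $z$. If $\delta'\ne0$, apply Lemma 5.1 to $\delta'$ with $\Omega=\{\omega\}$. The moves take place inside $C$, and alternative (b) is excluded because the support of $\delta'$ has $s_z=0$. So in any case $\delta|_C$ has degree $\le0$ for a positive weight. Lemma 2.2(c) gives (I).

From now on $\mu>0$.

**Step 2: we may assume that $\deg_{(0,1,1)}\delta=2\mu$.** Consider the normal cone and the tangent cone of $P$ at $p$:
$$\Omega=\{\omega:\ \omega\cdot p=\deg_\omega\delta\},$$
$$Q=\{u:\ \omega\cdot u\le\omega\cdot p\ \text{ for all }\omega\in\Omega\}=p+\mathbb R_{\ge0}(P-p).$$
By (5.1), $p$ is the unique maximizer of $\Lambda$ on $Q$.

An $\Omega$-move preserves $\deg_\omega\delta$ for all $\omega\in\Omega$. So after any sequence of $\Omega$-moves, the new Newton polytope lies in $Q$. By minimality it still contains $p$, and the new basis is again minimal.

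The cone $Q-p$ meets the closed positive orthant only in $0$. Separating it from the standard simplex shows that $\Omega$ contains a positive weight. After a small perturbation we get a positive weight $\omega$ in the relative interior of $\Omega$.

Put $\varepsilon=\delta_\omega$. Its polytope is the smallest face of $P$ containing $p$, so $\varepsilon$ is $\Omega$-homogeneous. Its degree $\omega\cdot p$ is positive, so it is an LND and preserves $\mathfrak m$. After any sequence of $\Omega$-moves we still have $p\in P(\varepsilon)$.

By Corollary 3.2, $\varepsilon$ kills an $\Omega$-homogeneous element with nonzero linear part. Since $\omega$ is positive, this element has the form $cv+h$, where $v$ is a variable, $c\in K^*$, and $h$ does not involve $v$. After an $\Omega$-move and a relabelling, $\varepsilon z=0$.

Apply Lemma 5.1 to $\varepsilon$. Alternative (a) is impossible, because $p\in P(\varepsilon)$ has positive coordinates. So (b) holds, with $n=\deg_{(0,1,1)}\varepsilon$. Let $J\subseteq P(\delta)$ be the segment joining the two points in (b).

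We have $2\mu\le p_x+p_y\le n$. On the other hand, the midpoint of $J$ has smallest coordinate $n/2$, so $\mu\ge n/2$. Thus $n=2\mu$.

Suppose that some $u\in P(\delta)$ has $u_x+u_y>n$. For small $t>0$, choose $v\in J$ so that the $x$- and $y$-coordinates of $tu+(1-t)v$ are equal. All three coordinates of this point exceed $n/2=\mu$, a contradiction. Hence $\deg_{(0,1,1)}\delta=n$.

**Step 3: conclusion.** Put $\bar\delta=\delta_{(0,1,1)}$. This is an LND that preserves $\mathfrak m$.

By minimality, in every basis of the class, $P(\delta)$ contains a point with all coordinates at least $n/2$. This has two consequences.

* **(i)** Every basis of the class has $\deg_{(0,1,1)}\delta\ge n$.
* **(ii)** In every basis of the class that defines the present $(0,1,1)$-grading, $P(\bar\delta)$ contains a point with all coordinates at least $n/2$.

By Corollary 3.2, $\bar\delta$ kills a homogeneous element with nonzero linear part. Its weight is $0$ or $1$. If the weight is $0$, then $\bar\delta z=0$ by Lemma 2.2(a), and Lemma 3.3(a) applies. So in both cases $\bar\delta$ kills a nonzero element of $S\cdot x+S\cdot y$. Write it as $c\cdot w$, where $w=b\cdot x-a\cdot y$ and $a,b$ are coprime.

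If the pair is not unimodular, then Lemma 4.3(b) and (i) give $e(n+1)=0$. This is (II).

It remains to exclude a unimodular pair. In that case a move of type (L), which preserves the grading, makes $w=x$.

*Suppose that $c$ is a scalar.* Then $\bar\delta x=0$. Apply Lemma 5.1 to $\bar\delta$, with $x$ in the role of $z$ and with $\Omega$ consisting of the present weight. Alternative (a) contradicts (ii).

In alternative (b), let $n'$ be the degree of $\bar\delta$ in $z$ and $y$ together. By (ii), $n'\ge n$. The support of $\bar\delta$ then contains a point with $s_x>n'$ and $s_y=n'+1$. This contradicts $s_x+s_y=n$.

*Suppose that $c$ is not a scalar.* Let $\bar c$ be its leading form. Take the top component of $\bar\delta$ for the $y$-degree, and then the top component of the result for the $z$-degree. We obtain a multihomogeneous LND $\theta\neq0$ that kills $\bar c\cdot x$. By (ii), its multidegree $s$ has $s_y>0$.

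By Lemmas 3.4 and 2.2(b), $\theta$ is nonzero on exactly one variable $v$, and $s_v=-1$. So $v\in\{z,x\}$. The last derivative of $v$ is $\theta v$, and it involves $y$. Apply Lemma 2.2(a), with $U$ consisting of the other member of $\{z,x\}$. It gives
$$\nu(\bar c\cdot x)=\deg_v(\bar c\cdot x)>0,$$
contrary to $\theta(\bar c\cdot x)=0$. ∎

## 6. Proofs of the main results

We fix notation for the two cases of Proposition 5.2.

In case (I), let $V_s$ be the span of the variables of weight $s$. Let $C_s$ be the subalgebra generated by the variables of smaller weight. Both $C_s$ and $V_s+C_s$ are invariant.

In case (II), the subalgebra $R^r_0=K[z]$ is invariant. The derivation therefore acts on $S=K[z]\otimes K[z]$, compatibly with the action of $S$ on $R$.

* If $r=1$, it acts on $M=R^1_1/K[z]$, which is a free $S$-module on $x,y$.
* If $r>1$, then $R^r_1=K[z]+S\cdot w$ is invariant, and hence so is $E=K\langle z,w\rangle$. The derivation acts on
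$$I=R^r_r/(R^r_r\cap E)\cong(Sx\oplus Sy)/Sw\cong aS+bS .$$

**Proposition 6.1.** *If $D$ is a diagonalizable derivation of $R$, then every class contains a basis of eigenvectors of $D$.*

*Proof.* Apply Proposition 5.2. Invariant subspaces and their quotients are sums of eigenspaces, and eigenvectors of a quotient lift to eigenvectors.

In case (I), choose an eigenbasis of each $(V_s+C_s)/C_s$ and lift it to eigenvectors in $V_s+C_s$. This is a block triangular, hence tame, change of basis.

In case (II), Lemma 2.2(c) and a translation of $z$ let us assume that $Dz=\lambda z$. The eigenspace decompositions make $S$ a graded ring and its invariant modules graded modules. The grading group is $(K,+)$.

Suppose that $r>1$. Let $E'$ be the sum of the components of $E$ of $w$-degrees $2,\dots,r$. There is an exact sequence of $S$-modules
$$0\to E'\to R^r_r/R^r_1\to I\to0 .$$
The surjection commutes with $D$, and the classes of $x,y$ define an $S$-linear section.

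Since $I$ is finitely generated, this section is a finite sum of homogeneous maps. Its degree-zero component is a section that commutes with $D$. This new section sends the generators of $I$ to $x+h_1$ and $y+h_2$, where $h_i\in E'$ and $b\cdot h_1=a\cdot h_2$.

By (2.1) in $E$, we have $(h_1,h_2)=(a\cdot h,b\cdot h)$ with $h\in E$. After the corresponding move (A), the space $K[z]+S\cdot x+S\cdot y$ is invariant. We are reduced to $r=1$.

For $r=1$ we show that $M$ has an $S$-basis of eigenvectors.

* If $\lambda=0$, the eigenspaces are direct summands of $M$. Either there is only one, or there are two, each projective of rank one. Such modules are free because $S$ is factorial.
* If $\lambda\ne0$, lift an eigenbasis of $M/(z_0,z_1)M$ to two eigenvectors. The degrees of $M$ lie in finitely many sets $\gamma+\mathbb N\lambda$, so the graded Nakayama lemma shows that these two elements generate $M$. They therefore form a basis.

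Lift this basis to eigenvectors in $R^1_1$. The resulting change of basis is a move (L) followed by elementary moves. ∎

**Proof of Theorem 1.3.** The first assertion follows from Proposition 6.1. An action of $\mathbb G_m^d$ is a $\mathbb Z^d$-grading. An additive embedding $\mathbb Z^d\to K$ turns it into a diagonalizable derivation whose eigenspaces are the graded components. Such an embedding exists if $d=1$ or if $K$ is algebraically closed. ∎

**Proof of Theorem 1.1.** Let $D$ be the Euler derivation of the standard basis. By Proposition 6.1, every class contains a basis that is homogeneous for the standard degree. Three homogeneous generators of $R$ must span its three-dimensional component of degree one. So this basis is a linear transform of the standard one. Hence there is only one class. ∎

**Proof of Theorem 1.2.** Let $\delta$ have the stated form, and put $w=b\cdot x-a\cdot y$. Then $\delta w\in K[z]$. So $\delta$ is locally nilpotent on $K\langle z,w\rangle$, and it maps $x$ and $y$ into this subalgebra. Thus it is an LND.

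Conversely, let $\delta$ be an LND. It suffices to find a basis and a coprime pair with
$$\delta z=0,\qquad\delta w\in K[z],\qquad\delta x,\ \delta y\in E=K\langle z,w\rangle.\tag{6.1}$$
Indeed, write $\delta x=f(z)+h_1$ and $\delta y=g(z)+h_2$, where the $h_i$ lie in the ideal of $E$ generated by $w$. Then $\delta w\in K[z]$ gives $b\cdot h_1=a\cdot h_2$, and (2.1) gives the stated form.

First consider a *triangular* derivation, meaning that $\delta z\in K$, $\delta x\in K[z]$ and $\delta y\in K\langle z,x\rangle$. If $\delta z=0$, then (6.1) holds with $(a,b)=(0,1)$.

Otherwise rescale $z$ so that $\delta z=1$. The map
$$u\mapsto\sum_{k\geq0}\frac{(-1)^k}{(k+1)!}\,z^{k+1}\delta^ku$$
is a right inverse of $\delta$ on $K[z]$ and on $K\langle z,x\rangle$. So elementary moves make $\delta x=\delta y=0$. A permutation returns us to the previous case.

Now apply Proposition 5.2. In case (I), $\delta$ is nilpotent on each $(V_s+C_s)/C_s$. A linear change of basis makes it triangular.

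In case (II), Lemma 2.2(b) gives $\delta z\in K$. So $\delta$ acts on $S$ as $\partial=(\delta z)(\partial_0+\partial_1)$. There are three possibilities.

*Let $r>1$.* Lemma 2.2(c) applied to $E$, together with local nilpotence, gives $\delta w\in K[z]$.

Identify $I$ with $aS+bS$. The map $\delta-\partial\colon I\to S$ is $S$-linear. By coprimality it is multiplication by some $\gamma\in S$. Since $\partial$ lowers degrees and $\partial+\gamma$ is locally nilpotent on $I$, we have $\gamma=0$.

So $I$ is $\partial$-stable. Its zero set over $\bar K$ is finite and nonempty, and hence is not invariant under a nonzero translation. Therefore $\delta z=0$ and $\delta$ acts as zero on $I$. This gives (6.1).

*Let $r=1$ and $\delta z=0$.* Then $\delta$ is a nilpotent $S$-linear endomorphism of $M\cong S^2$. If it is zero, then $\delta$ is triangular. Otherwise its kernel is $S\cdot w$ for a coprime pair $a,b$, and the kernel contains the image. This gives (6.1).

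*Let $r=1$ and $\delta z\ne0$.* Since $\partial z_0\in K^*$, Taylor expansion gives $M=K[z_0]\otimes_K\ker(\delta|_M)$. The kernel is isomorphic to $M/z_0M$, so it is free of rank two over $K[z_0-z_1]\cong S/(z_0)$. Thus $M$ has an $S$-basis killed by $\delta$. After a move (L), the derivation is triangular. ∎

**Proof of Corollary 1.4.** (1) Elementary automorphisms lift. For the converse, by Theorem 1.1 it suffices to abelianize the two families.

A map of type (L) induces an element of $GL_2(K[z])$. This is tame because $K[z]$ is Euclidean.

For type (A), write $a(z,z)=da_0$ and $b(z,z)=db_0$, where $c_1a_0+c_2b_0=1$ in $K[z]$. The change of coordinates
$$u=b_0x-a_0y,\qquad v=c_1x+c_2y$$
is tame. In these coordinates the induced map fixes $z$ and $u$, and adds a polynomial in $z,u$ to $v$. So it is tame.

The Nagata automorphism is wild by Shestakov and Umirbaev [SU]. Hence it does not lift.

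(2) Again it suffices to treat the generators, for which the argument is known [Sm, BY2]. Adjoin a variable $t$.

By Suslin's theorem [Su], $SL_3(S)$ is generated by elementary matrices. So for $B\in GL_2(S)$, the matrix $\operatorname{diag}(B,1)$ acts tamely on $x,y,t$.

For type (A), let $\sigma$ send $x,y$ to $x+a\cdot t,\ y+b\cdot t$, and let $\tau$ send $t$ to $t+h$, with the other variables fixed. Both maps are tame and fix $w$. The commutator $\tau\sigma\tau^{-1}\sigma^{-1}$ fixes $z$ and $t$, and sends $x,y$ to $x+a\cdot h,\ y+b\cdot h$.

(3) Grade $R=A*K[t]$ by the degree in $t$, so that $A$ is the component of degree zero. By Theorem 1.3, $R$ has a homogeneous basis. All degrees are nonnegative, so $A$ is freely generated by the basis elements of degree zero. Abelianizing $A*K[t]\cong R$ shows that there are exactly two of them. ∎
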